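# Moment graphs and Verma flags at the critical level

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fiebig identified the deformed Verma flags in a non-critical block of category $\mathcal O$ with sheaves on a moment graph. We extend this equivalence of exact categories to every critical block of every untwisted affine Kac–Moody algebra, with no integrality or regularity assumption. The Verma modules are replaced by quotients on which a single non-zero mode of the centre survives, and the sheaves acquire filtered stalks. We deduce a combinatorial description of all restricted critical blocks. We also deduce the Feigin–Frenkel multiplicity formula for all regular critical weights, integral or not.

## 1. Introduction

### 1.1. Previous results

The main theorem of [F1] is an exact equivalence $\mathcal M_\Lambda\cong\mathcal V_\Lambda$ between deformed Verma flags and moment graph sheaves, for non-critical $\Lambda$. At the critical level, the best results known to me are the following.

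* Arakawa and Fiebig [AF1, AF2] proposed to describe the restricted critical blocks combinatorially. They proved the linkage principle, and they proved the Feigin–Frenkel multiplicity conjecture for subgeneric blocks and for antidominant simple modules.
* Fiebig [F2] gave a moment graph description of certain *subquotients* of restricted blocks, attached to multiplicity-free projectives.
* Frenkel and Gaitsgory [FG], and recently Nam [N], proved derived equivalences with geometric categories. These concern Iwahori-integrable modules, hence integral weights.

Geometric approaches to the critical characters have also been announced in lectures, by Braverman–Finkelberg–Nakajima and, as I recall, by Dhillon–Yang. I know of no written account of them.

### 1.2. The modules

Let $\mathfrak g$ be a simple complex Lie algebra of rank $\ell$, with Cartan subalgebra $\mathfrak h$ and roots $\Phi$. Let
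$$\hat{\mathfrak g}=\mathfrak g[t^{\pm1}]\oplus\mathbb CK\oplus\mathbb CD=\mathfrak n_-\oplus\hat{\mathfrak h}\oplus\mathfrak n_+ .$$
Denote the null root by $\delta$, the Weyl vector by $\rho$, and the Chevalley generators of $\mathfrak n_-$ by $f_0,\dots,f_\ell$. Put $\mathbb N=\{0,1,\dots\}$.

Let $S=S(\mathfrak h)$, let $(R,\mathfrak m)$ be its localization at $S\mathfrak h$, and let $Q$ be its fraction field. Throughout, $A=R_{\mathfrak p}$ for a prime $\mathfrak p$, and $k$ is the residue field of $A$. Let $\tau:\hat{\mathfrak h}\to A$ be the natural map on $\mathfrak h$ and zero on $K,D$.

For $x=\bar x+c\delta\in\mathfrak h^*\oplus\mathbb C\delta$, write $M[x]$ for the weight space of weight $x-\rho+\tau$. The deformed critical category $\mathcal O_A$ of [AF2] consists of the locally $\mathfrak n_+$-finite $\hat{\mathfrak g}\otimes A$-modules with $M=\bigoplus M[x]$. We label highest weight modules by $x$ and write $L(x)$ for the simple ones.

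The Feigin–Frenkel centre provides operators $\zeta_{i,n}$ of weight $n\delta$, for $1\le i\le\ell$ and $n\in\mathbb Z$. They correspond to basic invariants $q_i$ of $\mathfrak g$ of degrees $d_i$. Here $d_\ell=\operatorname{ht}\delta$ is the Coxeter number and $d_i<d_\ell$ for $i<\ell$. Put
$$u=\zeta_{\ell,-1}.$$

A module is *restricted* if all $\zeta_{i,n}$ with $n\neq0$ act by zero. Call it *almost restricted* if all of these except possibly $u$ act by zero. Let $\Delta(x)$ be the largest almost restricted quotient of the Verma module. Then $\bar\Delta(x)=\Delta(x)/u\Delta(x)$ is the restricted Verma module. Subscripts indicate the base ring.

Fix any $\lambda\in\mathfrak h^*$. Let $\Phi_\lambda=\{\alpha\in\Phi:\langle\lambda,\alpha^\vee\rangle\in\mathbb Z\}$, with Weyl group $W_\lambda$, and put
$$\bar\Lambda=W_\lambda\lambda,\qquad \Lambda=\bar\Lambda+\mathbb Z\delta .$$
Up to tensoring with a one-dimensional module, every critical block is indexed by such a $\Lambda$.

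Let $\mathcal M_\Lambda$ be the exact category of almost restricted modules in $\mathcal O_R$ that have a finite filtration with subquotients $\Delta_R(x)$, $x\in\Lambda$. We call such a filtration a *$\Delta$-flag*.

### 1.3. The combinatorial category

For $\alpha\in\Phi_\lambda^+$ and $x\in\Lambda$ with $m=\langle x,\alpha^\vee\rangle\ne0$, set
$$\alpha{\uparrow}x=\begin{cases}x-m\alpha,&m<0,\\ x+m(\delta-\alpha),&m>0.\end{cases}$$
Thus $\alpha{\uparrow}\alpha{\uparrow}x=x+|m|\delta$. Let $\preceq$ be the order generated by $x\prec\alpha{\uparrow}x$ and $x\prec x+\delta$. Call a subset of $\Lambda$ *closed* if it is upward closed.

A *filtered lattice* over $A$ is a finitely generated torsion-free $A$-module $X$ with subspaces $F_y\subset X_Q$, $y\in\Lambda$, such that

* $F_{y+\delta}\subset F_y$, and $F_{y+n\delta}=0$ for $n\gg0$;
* $X_Q=\bigoplus_{\xi\in\bar\Lambda}X_Q(\xi)$, where $X_Q(\xi)=\bigcup_{\bar y=\xi}F_y$.

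Morphisms are linear maps preserving every $F_y$. The *support* of $X$ is the set of $y$ with $\operatorname{gr}_yX:=F_y/F_{y+\delta}\neq0$. The *stalk* $X^y$ is the image of $X$ in $X_Q(\bar y)/F_{y+\delta}$. For closed $J$, put $X_J=X\cap\sum_{y\in J}F_y$.

Let $V(x)$ be the free lattice of rank one with support $\{x\}$. For $\bar y=s_\alpha\bar x\neq\bar x$, put
$$E_\alpha(x,y)=\{(a,b)\in V(x)\oplus V(y):a\equiv b \bmod\alpha^\vee\}.$$

Let $\mathcal V_\Lambda$ be the category of filtered lattices $X$ over $R$ satisfying two conditions.

* **(V1)** $X/X_J$ is free for every closed $J$.
* **(V2)** For each prime $\mathfrak p$ of height one, $X_{\mathfrak p}$ is a direct sum of lattices $V(x)$ and, if $\mathfrak p=(\alpha^\vee)$ with $\alpha\in\Phi^+_\lambda$, lattices $E_\alpha(x,y)$ with $y\in\alpha{\uparrow}x+\mathbb N\delta$.

A sequence in $\mathcal V_\Lambda$ is *short exact* if $0\to X'_J\to X_J\to X''_J\to0$ is exact for all closed $J$.

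These objects are sheaves on the finite moment graph $\bar\Lambda$, in the sense of [F1], with a filtration on each generic stalk. If only one point of $\Lambda$ lay over each vertex, we would recover Fiebig's definition.

### 1.4. New results

Define the functor of Whittaker coinvariants
$$\mathbb VM=M\Big/\sum_{i=0}^{\ell}(f_i-1)M .$$
Let $F_y\subset(\mathbb VM)_Q$ be the image of the singular vectors in $M_Q[y]$.

**Theorem A.** *For every $\lambda$, the functor $\mathbb V:\mathcal M_\Lambda\to\mathcal V_\Lambda$ is an equivalence of exact categories, and $\mathbb V\Delta(x)=V(x)$.*

**Theorem B.** *For every $\lambda$ the following hold.*

1. *An object $X\in\mathcal V_\Lambda$ is projective if and only if all its stalks are free and, for each $\alpha\in\Phi_\lambda^+$, the lattice $X_{(\alpha^\vee)}$ is a sum of lattices $E_\alpha(x,\alpha{\uparrow}x)$ and lattices $V(x)$ with $s_\alpha\bar x=\bar x$.*
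2. *Each $V(x)$ is an admissible quotient of a unique indecomposable projective $\mathscr B(x)$. This is a summand of a Bott–Samelson lattice (§5), and*
$$[\bar\Delta_{\mathbb C}(y):L(x)]=\dim_Q\operatorname{gr}_y\mathscr B(x).$$
*Restricted Verma modules over $\mathbb C$ have finite length.*
3. *Let $\bar{\mathcal P}$ be the category of the $\mathscr B(x)$, with morphisms taken modulo $\mathfrak m$ and modulo those that map each $F_y$ into $F_{y+\delta}$. The category of restricted $\hat{\mathfrak g}$-modules of finite length in the block $\Lambda$ is equivalent to the category of finite-dimensional right $\bar{\mathcal P}$-modules.*

Let $\hat W$ be the affine Weyl group generated by the $s_{\alpha+n\delta}$ with $\alpha\in\Phi_\lambda$. It acts on $\Lambda$. Let $p_{z,w}$ be its periodic polynomials, normalized as in §6.

**Theorem C.** *Suppose $\langle\lambda,\alpha^\vee\rangle<0$ for all $\alpha\in\Phi_\lambda^+$. Then, for $w\in\hat W$ and $y\in\Lambda$,*
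$$[\bar\Delta_{\mathbb C}(y):L(w\lambda)]=\sum_{z\in\hat W,\ z\lambda=y}p_{z,w}(1).$$

Multiplicities are invariant under shifts by $\delta$, so this determines all simple characters in all regular critical blocks. It is the Feigin–Frenkel formula. In [AF1] it is conjectured with a single term, under a further regularity hypothesis. The sum accounts for the stabilizer of $\lambda$ in $\hat W$.

For integral $\lambda$, Theorem C may be derivable from the geometric work above, and I claim no priority in that case. I do not treat twisted affine algebras. For singular $\lambda$, I obtain Theorem B but no closed formula.

**Sources of ideas.** Reduction to codimension one comes from [AJS] and [F1], and the free-stalk argument adapts one in [F1]. Similar filtered lattices, indexed by alcoves and carrying a Hecke action, were studied by Fiebig–Lanini [FL] and Abe [A]. In finite type, Backelin [B] related Whittaker functors to Soergel's functor. The main new ingredients are the choice to keep exactly the operator $u$, and Proposition 2.

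### 1.5. Quoted results

Besides standard facts on Soergel bimodules and two theorems stated in §6, we use the following.

**(K1)** (Feigin–Frenkel; see [Fr].) The $\zeta_{i,n}$ commute with $[\hat{\mathfrak g},\hat{\mathfrak g}]$ and with each other. The PBW symbol of $\zeta_{i,-n}$ is the coefficient of $t^n$ in $q_i(X)$, as a function of $X\in\mathfrak g((t))$.

**(K2)** [BKV] The map from the Iwahori subalgebra of $\mathfrak g[[t]]$ to the arc space of $\mathfrak g/\!/G$, given by the $q_i$, is flat.

**(K3)** [Ko] A sum of non-zero root vectors for all the simple affine roots is regular semisimple in $\mathfrak g((t))$.

**(K4)** [KK] If $[\bar\Delta_{\mathbb C}(y):L(x)]\ne0$ and one of $x,y$ lies in $\Lambda$, then both do, and $x\preceq y$.

**(K5)** [AF1, AF2] Let $\operatorname{ht}\mathfrak p\le1$ and $x\in\Lambda$. Then $[\bar\Delta_k(y):L_k(x)]=1$ if $y=x$, or if $\mathfrak p=(\alpha^\vee)$ with $\alpha\in\Phi^+_\lambda$ and $y=\alpha{\uparrow}x$. Otherwise this multiplicity is $0$.

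**(K6)** [AF2, §2] Let $\Omega=\{x:x\le\nu\}$, for the usual order on weights. Among the objects of $\mathcal O_A$ with weights in $\Omega$, each $L(x)$ with $x\in\Omega$ has a finitely generated projective cover.

## 2. The Whittaker functional

View $S(\mathfrak n_-)$ as the ring of functions on the completion of $\mathfrak n_+$. For $n\geq1$, let $q_{i,n}\in S(\mathfrak n_-)$ be the coefficient of $t^n$ in $q_i(X)$.

**Lemma 1.** *The $q_{i,n}$ form a regular sequence, in any order.*

*Proof.* By (K2), the coefficients with $0\le n\le N$ cut out a subset of codimension $\ell(N+1)$ in the Iwahori subalgebra modulo $t^{N+1}$. Those with $n=0$ cut out, as a set, the image of $\mathfrak n_+$, which has codimension $\ell$. So the other $\ell N$ homogeneous polynomials cut out a subset of codimension $\ell N$ in that image. ∎

By (K1), $\zeta_{i,-n}$ acts on the PBW-graded Verma module as multiplication by $q_{i,n}$. Hence the Verma module is free over $A[\zeta_{i,n}:n<0]$, and the weight spaces of $\Delta_A(x)$ and $\bar\Delta_A(x)$ are free. Moreover,
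$$\operatorname{gr}\Delta_k(x)=k\otimes S(\mathfrak n_-)/I,\qquad I=\big(q_{i,n}:(i,n)\ne(\ell,1)\big),$$
and $q_{\ell,1}$ is a non-zero-divisor in this ring.

Let $\psi$ be the character of $U(\mathfrak n_-)$ with $\psi(f_i)=1$, viewed as a functional on the Verma module. It kills every PBW monomial of weight $-\mu$ with fewer than $\operatorname{ht}\mu$ factors. Since $d_i<n\operatorname{ht}\delta$ unless $(i,n)=(\ell,1)$, it descends to $\Delta(x)$. It identifies $\mathbb V\Delta_A(x)$ with $A$.

Write $\delta=\sum a_i\alpha_i$. By weight and degree, $q_{\ell,1}$ is a non-zero multiple of $\prod f_i^{a_i}$. We rescale $u$ so that $\psi(um)=\psi(m)$ for all $m$.

**Proposition 2.** *If $m\in\Delta_k(x)$ is a non-zero singular weight vector, then $\psi(m)\ne0$. Hence $\ker\psi$ contains no non-zero submodule.*

*Proof.* An element $e\in\mathfrak n_+$ preserves the PBW filtration. On the associated graded module it acts as the derivation $\partial_e$ given by the vector field $X\mapsto[X,e]$. This derivation kills the $q_{i,n}$ and the $f_i$, so it acts on
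$$\Gamma=\operatorname{gr}\Delta_k(x)/(f_0-1,\dots,f_\ell-1).$$
Grade $\Gamma$ by giving root vectors of height $-j$ the degree $j-1$. Then $\Gamma_0=k$, and $\Gamma_+$ is the ideal of a point $\Psi\in\mathfrak n_+$ as in (K3).

We claim that the common kernel of the $\partial_e$ on $\Gamma$ is $k$. The dual of $(\Gamma_+/\Gamma_+^2)_j$, for $j\geq 1$, consists of the $Y\in\mathfrak n_+$ of height $j+1$ with $dq_i(\Psi)(Y)=0$ for all $i$. Since $\Psi$ is regular semisimple, such a $Y$ equals $[\Psi,e]$ for some $e$ in the loop algebra. By homogeneity we may take $e$ of height $j$, so $e\in\mathfrak n_+$.

Choose homogeneous $g_a\in\Gamma_+$ lifting a basis of $\Gamma_+/\Gamma_+^2$. By the above there are homogeneous $e_a\in\mathfrak n_+$ with $\partial_{e_a}g_b\equiv\delta_{ab}$ modulo $\Gamma_+$. The derivation $\sum g_a\partial_{e_a}$ is a finite sum in each degree. It acts on $\Gamma_+^r/\Gamma_+^{r+1}$ as multiplication by $r$. The claim follows.

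Now let $m$ have weight $x-\mu$ and symbol $\phi\ne0$ of PBW degree $d$. Since $\prod f_i^{a_i}$ is a non-zero-divisor, $\phi$ stays non-zero after inverting all $f_i$. The weights of the $f_i$ form a basis of the root lattice, so each weight space of the localized ring maps isomorphically onto $\Gamma$.

The image of $\phi$ in $\Gamma$ is therefore non-zero. It has degree $\operatorname{ht}\mu-d$ and is killed by all $\partial_e$. By the claim, $d=\operatorname{ht}\mu$ and the image is a non-zero constant. This constant is $\psi(m)$. ∎

## 3. Projective modules

From now on, modules are almost restricted unless stated otherwise.

**Lemma 3.** *Direct summands of modules with a $\Delta$-flag have a $\Delta$-flag. So do kernels of surjections between such modules.*

*Proof.* Let $M$ have a $\Delta$-flag and let $y$ be a maximal weight of $M$. Induction on the flag shows that $M[y]$ is free and that $\Delta(y)\otimes_AM[y]\to M$ is injective, with a cokernel that has a $\Delta$-flag. This map is functorial. Both assertions follow by induction on the length, the second using the snake lemma. ∎

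Take $\Omega$ as in (K6), large enough to contain the finitely many points of $\Lambda$ under discussion. Let $P^\Omega_A(x)$ be the largest almost restricted quotient of the cover in (K6). It is a projective cover of $L(x)$ among almost restricted modules with weights in $\Omega$. We call finite sums of these modules *$\Omega$-projective*.

**Lemma 4.** *The module $P_A^\Omega(x)$ has a $\Delta$-flag, in which $\Delta(y)$, for $y\in\Omega$, occurs $[\bar\Delta_k(y):L_k(x)]$ times.*

*Proof.* Let $T(x)$ represent $M\mapsto M[x]$ on all objects of $\mathcal O_A$ with weights in $\Omega$. It is free over $U(\mathfrak n_-)\otimes A$, and
$$T(x)/\mathfrak n_-T(x)=U(\mathfrak n_+)_{\le\nu-x}\otimes A.$$
Enumerate the operators $\zeta_{i,n}$ with $n>0$ as $\eta_1,\eta_2,\dots$. Only finitely many of them act non-trivially on $T(x)$. Letting $\nu$ grow, we obtain commuting operators $\eta_j$ on $U(\mathfrak n_+)\otimes k$, depending on $x$ only through $\bar x$. By (K1) and Lemma 1, with $\mathfrak n_+$ and $\mathfrak n_-$ exchanged, their symbols form a regular sequence. Hence so do the operators.

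Put $T_j(x)=T(x)/(\eta_1,\dots,\eta_j)T(x)$. If $\eta_{j+1}$ has weight $n\delta$, it defines a map $T_j(x+n\delta)\to T_j(x)$ with cokernel $T_{j+1}(x)$. By regularity, this map is injective modulo $\mathfrak n_-$ and $\mathfrak p$. The graded Nakayama lemma now shows, by induction on $j$, that every $T_j(x)$ is free over $U(\mathfrak n_-)\otimes A$. So $T_j(x)$ has a flag of ordinary Verma modules.

Verma modules are free over the negative modes. Hence the largest almost restricted quotient $T'(x)$ of $T(x)$ has a $\Delta$-flag. The character of $U(\mathfrak n_+)/(\eta_1,\eta_2,\dots)$ is $\prod(1-e^\gamma)^{-1}$, the product being over the positive real roots. Therefore
$$(T'(x):\Delta(y))=\dim\bar\Delta_k(y)[x].$$
On the other hand, $T'(x)=\bigoplus_zP^\Omega_A(z)^{\dim L_k(z)[x]}$. By Lemma 3 the summands have $\Delta$-flags. Comparing the two formulas for all $x$ gives
$$\operatorname{ch}\bar\Delta_k(y)=\sum_z(P^\Omega_A(z):\Delta(y))\operatorname{ch}L_k(z).\qquad∎$$

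An $\Omega$-projective $P$ is a summand of a sum of modules $T'(x)$. So its localizations are $\Omega$-projective. Also, $\operatorname{Hom}(P,M)$ is a summand of a finite sum of weight spaces of $M$, whenever $M$ has weights in $\Omega$.

By (K5), the composition factors of $\Delta_Q(y)$ are the $L_Q(y-n\delta)$, $n\in\mathbb N$. Together with Proposition 2, this gives
$$\operatorname{Hom}(\Delta_Q(x),\Delta_Q(y))=\begin{cases}Q\,u^n,&y=x+n\delta,\ n\in\mathbb N,\\0,&\text{otherwise.}\end{cases}\tag{1}$$

Let $x,y\in\Lambda$. Every extension $0\to\Delta_A(y)\to M\to\Delta_A(x)\to0$ comes from a map $\ker(P^\Omega_A(x)\to\Delta_A(x))\to\Delta_A(y)$. So Lemma 4, (1), (K4) and (K5) give the following.

**Corollary 5.** *Suppose such an extension does not split. Then $A\ne Q$. If $A=R$, then $x\prec y$. If $\operatorname{ht}\mathfrak p=1$, then $\mathfrak p=(\alpha^\vee)$ with $\alpha\in\Phi_\lambda^+$, and $y\in\alpha{\uparrow}x+\mathbb N\delta$.*

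## 4. Proof of Theorem A

All $\Delta$-flags in this section have highest weights in $\Lambda$.

### Step 1. $\mathbb V$ is fully faithful over every $A$

Let $M$ have a $\Delta$-flag of length $n$. The functor $\mathbb V$ is right exact and commutes with base change, so $\mathbb VM$ has $n$ generators. By Corollary 5, $M_Q$ is a direct sum of modules $\Delta_Q(x)$, so $\mathbb VM$ has rank $n$. Hence $\mathbb VM$ is free.

It follows that $\mathbb V$ takes short exact sequences of such modules to split exact sequences of $A$-modules. By (1), $\mathbb V\Delta(x)=V(x)$, and $\mathbb V$ is fully faithful over $Q$.

Let $g:M_Q\to N_Q$ be such that $\mathbb Vg$ maps $\mathbb VM$ into $\mathbb VN$. We must show $g(M)\subset N$. As $N$ is $A$-free, we may assume that $A$ is a discrete valuation ring, with uniformizer $\varpi$.

Choose $r\ge0$ minimal with $\varpi^rg(M)\subset N$. If $r>0$, the reduction of $\varpi^rg$ has as image a non-zero submodule $N'\subset N_k$ that maps to zero in $\mathbb VN_k$. Let $N_i$ be the first step of a $\Delta$-flag of $N$ with $N'\subset (N_i)_k$. The map $\mathbb V(N_i)_k\to\mathbb VN_k$ is injective. So the image of $N'$ in $(N_i/N_{i-1})_k$ is a non-zero submodule killed by $\psi$. This contradicts Proposition 2.

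### Step 2. Condition (V2)

Let $\operatorname{ht}\mathfrak p=1$ and let $M$ have a $\Delta$-flag over $A$. By Corollary 5 we may assume that $\mathfrak p=(\alpha^\vee)$ and that the flag lies over two distinct vertices $\xi$ and $\xi'=s_\alpha\xi$. Put $X=\mathbb VM$. Let $X(\xi)$ and $X(\xi')$ be its projections to the two components of $X_Q$.

The Casimir operator acts on $X_Q(\xi)$ by $(\xi+\tau,\xi+\tau)-(\rho,\rho)$. Its two eigenvalues differ by a non-zero scalar multiple of $\alpha^\vee$. Hence $\alpha^\vee X(\xi)\subset X$. Thus $X$ is the fibre product of two surjections
$$X(\xi)\to U\leftarrow X(\xi')$$
onto a $k$-vector space $U$.

The filtrations of $X(\xi)$ and $X(\xi')$ induce two filtrations of $U$. Choose a basis of $U$ adapted to both. Lift it to $X(\xi)$, keeping each vector in its filtration step. Complete the lifts to an adapted basis of $X(\xi)$. By subtracting combinations of the lifts, we can arrange that the added vectors map to zero in $U$. Do the same for $X(\xi')$. This decomposes $X$ into lattices $V(x)$ and $E_\alpha(x,y)$.

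By Step 1 and Lemma 3, a summand $E_\alpha(x,y)$ comes from a non-split extension between $\Delta(x)$ and $\Delta(y)$. By Corollary 5, $y\in\alpha{\uparrow}x+\mathbb N\delta$, after exchanging $x$ and $y$ if necessary. This proves (V2).

Since $\mathbb VP_A^\Omega(x)$ is indecomposable, Lemma 4 and (K5) also give
$$\mathbb VP^\Omega_A(x)\cong\begin{cases}E_\alpha(x,\alpha{\uparrow}x),&\mathfrak p=(\alpha^\vee)\text{ and }\alpha{\uparrow}x\text{ is defined and lies in }\Omega,\\ V(x),&\text{otherwise.}\end{cases}\tag{2}$$

### Step 3. Condition (V1) and exactness

Let $M\in\mathcal M_\Lambda$ and let $J$ be closed. By Corollary 5 we can reorder a flag of $M$ to obtain a submodule $M_J$ with a flag in $J$, such that $M/M_J$ has a flag outside $J$. Then $\mathbb V(M_J)=(\mathbb VM)_J$, since both are saturated in $\mathbb VM$ and they agree over $Q$. This gives (V1).

By Lemma 4, (K4) and (1), $M_J$ is the sum of the images of all maps $P^\Omega_R(x)\to M$ with $x\in J\cap\Omega$. So $M\mapsto M_J$ preserves surjections. Short exact sequences in $\mathcal M_\Lambda$ split over $Q$, which gives exactness on the left and in the middle. Thus $\mathbb V:\mathcal M_\Lambda\to\mathcal V_\Lambda$ is exact.

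### Step 4. Stalks

By definition, $\operatorname{Hom}(X,V(y))=\operatorname{Hom}_R(X^y,R)$.

**Lemma 6.** *If $P\in\mathcal M_\Lambda$ is $\Omega$-projective and $y\in\Lambda\cap\Omega$, then $(\mathbb VP)^y$ is free.*

*Proof.* Choose a basis $g_1,\dots,g_r$ of the free module $\operatorname{Hom}(P,\Delta_R(y))$. It reduces to a basis of $\operatorname{Hom}(P,\Delta_{\mathbb C}(y))$. By Proposition 2, the functionals $\mathbb Vg_i$ are linearly independent modulo $\mathfrak m$. So they define a surjection $(\mathbb VP)^y\to R^r$. The source is torsion-free, and it has rank $r$ by Step 1. Hence the surjection is an isomorphism. ∎

**Lemma 7.** *Let $0\to V(y)^r\to Y\to X\to0$ be a sequence of filtered lattices that is exact over $R$ and splits at every prime of height one. If $X^y$ is free, the sequence splits.*

*Proof.* The kernel of the surjection $Y^y\to X^y$ is torsion-free, contains $R^r$, and agrees with $R^r$ at all primes of height one. So it equals $R^r$. As $X^y$ is free, there is a retraction $Y^y\to R^r$, and hence a retraction $Y\to V(y)^r$. The resulting section is filtered because the sequence splits over $Q$. ∎

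### Step 5. Essential surjectivity

Call a chain $J_0\subset\dots\subset J_n$ of closed sets *full* for a finite family of lattices if their supports lie in $J_n\setminus J_0$ and each $J_i\setminus J_{i-1}$ contains at most one point of the union of the supports. Full chains exist. We prove slightly more than essential surjectivity.

**Lemma 8.** *Suppose $X$ satisfies (V2), and the modules $X_{J_i}/X_{J_{i-1}}$ are free for one full chain. Then $X\cong\mathbb VM$ for some $M\in\mathcal M_\Lambda$.*

*Proof.* We use induction on the rank. Let $J$ be the first member of the chain with $X_J\ne0$, so that $X_J\cong V(y)^r$. The quotient $X'=X/X_J$ satisfies the same hypotheses, so $X'=\mathbb VN$ for some $N$.

Choose $\Omega$ containing the support of $X$. By Lemma 3 there is an exact sequence $0\to N'\to P\to N\to0$ in $\mathcal M_\Lambda$ with $P$ $\Omega$-projective.

We claim that $\mathbb VP\to X'$ lifts to $X$ at each prime of height one. By (V2), the map $X_{\mathfrak p}\to X'_{\mathfrak p}$ is a direct sum of identities, maps to zero, and projections $E_\alpha(x',y')\to V(x')$ with $y'\in\alpha{\uparrow}x'+\mathbb N\delta$. Consider a non-zero map from one of the lattices (2) to such a $V(x')$.

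* If its source were $V(x)$, then $x'\in x+\mathbb N\delta$. So $\alpha{\uparrow}x\le y'$ would lie in $\Omega$, which (2) excludes.
* If its source is $E_\alpha(x,\alpha{\uparrow}x)$, then $x'$, and hence $y'$, lies in $\{x,\alpha{\uparrow}x\}+\mathbb N\delta$. The source is free of rank one over the ring $\mathcal E=\{(a,b):a\equiv b\bmod\alpha^\vee\}$. So an $\mathcal E$-linear lift exists. By the position of $x'$ and $y'$, it is filtered.

This proves the claim. Now apply Lemmas 6 and 7 to $X\times_{X'}\mathbb VP\to\mathbb VP$. We obtain a lift $\mathbb VP\to X$ over $R$.

By Step 1, its restriction $\mathbb VN'\to V(y)^r$ comes from a map $N'\to\Delta(y)^r$. Let $M$ be the pushout of $P$ along this map. Then $\mathbb VM\to X$ is a morphism between two extensions of $X'$ by $V(y)^r$, both split over $Q$. It is therefore an isomorphism of filtered lattices. ∎

### Step 6. $\mathbb V$ reflects exactness

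**Lemma 9.** *A complex $M'\to M\to M''$ in $\mathcal M_\Lambda$ is short exact if its image under $\mathbb V$ is short exact on the subquotients of one full chain.*

*Proof.* On each subquotient we have a split exact sequence of sums of a single $V(y)$. By Steps 1 and 3, the corresponding sequence of modules $M_{J_i}/M_{J_{i-1}}$ is exact. A finitely filtered complex with exact subquotients is exact. ∎

Theorem A is proved. By Lemma 3, $\mathcal V_\Lambda$ is closed under direct summands.

## 5. Proof of Theorem B

### 5.1. The criterion

If $N$ is projective in $\mathcal M_\Lambda$, then by Lemma 3 it is $\Omega$-projective for all large $\Omega$. So $\mathbb VN$ satisfies the conditions of B(1), by Lemma 6 and (2).

Conversely, suppose $\mathbb VN$ satisfies these conditions. By (2) and Step 1, $N_{\mathfrak p}$ is $\Omega$-projective for all large $\Omega$ and all $\mathfrak p$ of height one. By Lemma 7, every extension of $N$ by a module $\Delta(y)$ splits. So $N$ is projective in $\mathcal M_\Lambda$. This proves B(1).

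### 5.2. Translation functors

The group $\hat W$ acts on $\mathfrak a=\mathbb R\Phi_\lambda^\vee$ by affine maps, and on $R$ through $W_\lambda$. We regard affine roots and elements of $\Lambda$ as affine functions on $\mathfrak a$, with $\delta=1$. The simple reflections of $\hat W$ are the reflections in the walls of the alcove
$$\mathsf A_1=\{p\in\mathfrak a:0<\alpha(p)<1\text{ for all }\alpha\in\Phi^+_\lambda\}.$$

Let $s=s_\beta$ be a simple reflection. Then $\beta\in\{\alpha,\delta-\alpha\}$ for some $\alpha\in\Phi_\lambda^+$. Put $\varpi=\alpha^\vee$.

Let ${}^sX$ be $X$ with the action of $R$ twisted by $s$, and with $F_y({}^sX)=F_{sy}X$. Define
$$\Theta_sX=R\otimes_{R^s}X\hookrightarrow X\oplus{}^sX,\qquad r\otimes m\mapsto(rm,s(r)m),$$
with the induced filtration. The embedding is an isomorphism after inverting $\varpi$.

If $sx=x$, then $\Theta_sV(x)\cong V(x)^2$. Otherwise $\{x,sx\}=\{x_-,x_+\}$ with $x_+=\alpha{\uparrow}x_-$, and $\Theta_sV(x)\cong E_\alpha(x_-,x_+)$. We call $\Theta_{s_1}\cdots\Theta_{s_n}V(x)$ a *Bott–Samelson lattice*.

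**Lemma 10.** *The functor $\Theta_s$ is an exact, self-adjoint endofunctor of $\mathcal V_\Lambda$. In particular, it preserves projectives.*

*Proof.* We begin with an observation over $R$ or $R_{(\varpi)}$.

$(*)$ Let $0\to V(y)^b\to Y\to V(x)^a\to0$ be exact and split over $Q$, with $sx\ne x$ and $y\in sx+\mathbb N\delta$. Suppose $Y$ is stable under $\mathcal E$. Then the sequence splits after applying $\Theta_s$.

Indeed, $\mathcal E$ is generated by $\epsilon=(\varpi,-\varpi)$, and $1\otimes\epsilon$ is the operator $\epsilon$ of $\Theta_sY$. So $\Theta_sY$ is an $\mathcal E$-module. Its quotient $\Theta_sV(x)^a$ is $\mathcal E$-free. Any $\mathcal E$-linear section is filtered, because $(\Theta_sY)_Q=F_x\oplus F_{sx}$.

*Condition (V2).* At $\mathfrak p=(\varpi)$, apply $(*)$ to each summand $E_\alpha(x,y)$ of $X_{\mathfrak p}$. At any other prime, $(\Theta_sX)_{\mathfrak p}=X_{\mathfrak p}\oplus{}^s(X_{s\mathfrak p})$. Since $s$ permutes the positive integral real roots other than $\beta$, it carries the pairs $(x,y)$ allowed at $s\mathfrak p$ to pairs allowed at $\mathfrak p$.

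*Condition (V1) and exactness.* Choose $p$ in the interior of the face $\beta=0$ of $\mathsf A_1$. The function $x\mapsto x(p)$ is $s$-invariant. It increases strictly along all generating relations of $\preceq$ except $x_-\prec x_+$. So there is an exhaustive chain of $s$-stable closed sets whose steps are single $s$-orbits. For these sets, $(\Theta_sX)_J=\Theta_s(X_J)$.

Let $Y$ be a subquotient of $X$ for this chain. If $Y$ is supported at a fixed point $x$, then $\Theta_sY$ is a sum of copies of $V(x)$. Otherwise $Y$ is an extension of $V(x_-)^a$ by $V(x_+)^b$. It is $\mathcal E$-stable, since it is free and satisfies (V2). By $(*)$, $\Theta_sY\cong E_\alpha(x_-,x_+)^{a+b}$.

Refine the chain to a full one. Lemma 8 then gives $\Theta_sX\in\mathcal V_\Lambda$. For a short exact sequence in $\mathcal V_\Lambda$, each induced sequence $\Theta_sY'\to\Theta_sY\to\Theta_sY''$ is exact and consists of free modules over $R$ or $\mathcal E$, so it splits. Lemma 9 gives the exactness of $\Theta_s$.

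*Adjunction.* An $R^s$-linear map $g:X\to Y$ corresponds to the $R$-linear maps
$$r\otimes m\mapsto rg(m)\qquad\text{and}\qquad m\mapsto\varpi\otimes g(m)+1\otimes g(\varpi m).$$
These are the usual bijections with $\operatorname{Hom}_R(\Theta_sX,Y)$ and $\operatorname{Hom}_R(X,\Theta_sY)$. Over $Q$, write $g=g_1+g_s$, with $g_1$ linear and $g_s$ semilinear for $s$. The two maps have components
$$(g_1,g_s)\qquad\text{and}\qquad(2\varpi g_1,-2\varpi g_s).\tag{3}$$
So one is filtered if and only if the other is. ∎

### 5.3. Soergel bimodules

Let $\tilde S$ be the symmetric algebra of the Cartan subalgebra of the Kac–Moody algebra attached to the simple roots of $\hat W$. We use Soergel bimodules over $\tilde S$ [S2]. The indecomposable ones are denoted $B_w$. If $G$ is a finite standard parabolic subgroup with longest element $w_G$, then $B_{w_G}=\tilde S\otimes_{\tilde S^G}\tilde S$, generated in degree $-l(w_G)$.

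Choose a graded algebra map $\pi:\tilde S\to S$ sending each simple coroot to its finite part. It is $\hat W$-equivariant on the subalgebra generated by the coroots.

A product $B_{w_{G_1}}\cdots B_{w_{G_n}}$ has a left basis consisting of pure tensors of polynomials in the coroots. Consider its embedding
$$r_0\otimes\dots\otimes r_n\mapsto\big(r_0\,g_1(r_1\,g_2(\cdots))\big)_{g_i\in G_i}.$$
In this basis, the embedding has a square matrix that specializes under $\pi$ to the corresponding matrix for $S$. The latter has non-zero determinant.

So the decomposition according to the product $g_1\cdots g_n\in\hat W$ is defined over $\tilde S_{\ker\pi}$. Bimodule maps preserve it, since $\hat W$ acts faithfully on $\tilde S$. Hence $Q\otimes_{\tilde S}B$ is functorially graded by $\hat W$, for every Soergel bimodule $B$.

For $x\in\Lambda$, let $B*x$ be $R\otimes_{\tilde S}B$, where $F_y$ is the sum of the $w$-components with $wx\in y+\mathbb N\delta$. By construction,
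$$(B_{s_1}\cdots B_{s_n}B_{w_G})*x=\Theta_{s_1}\cdots\Theta_{s_n}(B_{w_G}*x).\tag{4}$$
The case $G=1$ shows that every $B*x$ lies in $\mathcal V_\Lambda$.

Call $G$ *special* if it is the stabilizer of a vertex of $\mathsf A_1$ and maps isomorphically onto $W_\lambda$.

**Lemma 11.** *If $G$ is special, then $B_{w_G}*x$ is projective. Hence so are the objects (4).*

*Proof.* We apply B(1) to $R\otimes_{S^G}S\subset\bigoplus_{g\in G}V(gx)$. Since $G$ fixes a point of $\mathfrak a$, the orbit $Gx$ maps injectively to $\bar\Lambda$. So a non-zero stalk is the projection to one coset of the reflection group $G_x$. It is a twist of $R\otimes_{S^{G_x}}S$, and is therefore free.

At $(\alpha^\vee)$, the lattice is a sum of copies of $\{(a,b):a\equiv b\}$, indexed by the pairs $\{g,s_\gamma g\}$. Here $s_\gamma\in G$ lifts $s_\alpha$. Since $\gamma$ vanishes at a vertex of $\mathsf A_1$, we may take $\gamma\in\{\alpha,\delta-\alpha\}$. So each summand is either $E_\alpha(x',\alpha{\uparrow}x')$, or $V(x')^2$ with $s_\alpha\bar x'=\bar x'$. ∎

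### 5.4. Parts (2) and (3)

Fix $x\in\Lambda$. Choose a Weyl chamber $C\subset\mathfrak a$ such that $\langle x,\alpha^\vee\rangle\le0$ whenever $\alpha\in\Phi_\lambda$ is negative on $C$. Choose $w\in\hat W$ with $\overline{wx}$ antidominant. Multiplying $w$ by a translation, we may assume $w^{-1}\mathsf A_1\subset C$.

Let $w=s_n\cdots s_1$ be reduced, and put $x_j=s_j\cdots s_1x$. Every positive root made negative by $w$ is negative on $w^{-1}\mathsf A_1$, so its finite part is negative on $C$. Hence
$$x=x_0\preceq x_1\preceq\dots\preceq x_n.$$

There are therefore admissible epimorphisms $\Theta_{s_j}V(x_j)\to V(x_{j-1})$. For $G=W_\lambda$ there is also one from $B_{w_G}*x_n$ to $V(x_n)$, since $x_n$ is the least element of $Gx_n$. So $V(x)$ is an admissible quotient of the projective object $\Theta_{s_1}\cdots\Theta_{s_n}(B_{w_G}*x_n)$. This object is a summand of a Bott–Samelson lattice.

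The corresponding module is $\Omega$-projective for large $\Omega$, and has $P^\Omega_R(x)$ as a summand. Thus $P(x)=P_R^\Omega(x)$ is projective in $\mathcal M_\Lambda$ and independent of large $\Omega$. Every projective object is a sum of such modules.

Put $\mathscr B(x)=\mathbb VP(x)$. Lemma 4 gives the multiplicity formula. Each $\mathscr B(x)$ has finite support, multiplicities are invariant under shifts by $\delta$, and $\bar\Lambda$ is finite. So each $\bar\Delta_{\mathbb C}(y)$ has finite length. This proves B(2).

The modules $\bar P(x)=P(x)/(\mathfrak m,u)P(x)$ are therefore projective covers of the simple objects in the restricted category of finite length. By projectivity, $\operatorname{Hom}(\bar P(x),\bar P(y))$ is the quotient of $\operatorname{Hom}(P(x),P(y))$ by $\mathfrak m$ and by the maps that factor through $u:P(y-\delta)\to P(y)$.

The lattice $\mathbb VP(y-\delta)$ is $\mathbb VP(y)$ with each $F_z$ replaced by $F_{z+\delta}$, and $\mathbb Vu$ is the identity map of the lattice. So the $\bar P(x)$ form the category $\bar{\mathcal P}$. This proves B(3). ∎

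## 6. Proof of Theorem C

### 6.1. Periodic polynomials

We follow [L] and [S1, §4], writing the Hecke action on the left. The periodic module is free over $\mathbb Z[v^{\pm1}]$ on the alcoves $\mathsf A_z=z^{-1}\mathsf A_1$.

Let $d(z)$ be the signed number of root hyperplanes crossed in going from $\mathsf A_1$ to $\mathsf A_z$. As $\lambda$ is regular and antidominant, $d(sz)=d(z)+1$ exactly when $sz\lambda\prec z\lambda$. The Kazhdan–Lusztig generators act by
$$\underline H_s\mathsf A_z=\mathsf A_{sz}+v^{d(sz)-d(z)}\mathsf A_z .$$
Lusztig's canonical elements are $\underline P_w=\sum_zp_{z,w}\mathsf A_z$. They satisfy $p_{w,w}=1$ and $p_{z,w}\in v\mathbb Z[v]$ for $z\ne w$.

For a special point $\omega$, write $\omega+\mathsf A_1=\mathsf A_a$. The alcoves around $\omega$ are the $\mathsf A_{ga}$, with $g$ in a special subgroup $G$, and $d(ga)=d(a)-l(g)$. Put $\mathsf E_\omega=\sum_{g\in G}v^{l(g)}\mathsf A_{ga}$. We need two further results.

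**(K7)** ([L, Theorem 5.2]; see also [RW, §2].) For each $w$ there are a special point $\omega$ and an element $b$, maximal in $bG$, with the following property: if $\underline H_b=\theta\,\underline H_{w_G}$ in the Hecke algebra, then $\underline P_w=\theta\,\mathsf E_\omega$.

**(K8)** (Soergel's conjecture [EW].) The class of $B_b$ in the Hecke algebra is $\underline H_b$.

Fix $w$, and fix $\omega,a,G,b$ as in (K7). We will show that $B_b*a\lambda\cong\mathscr B(w\lambda)$.

### 6.2. Two characters

Let $B$ be a graded summand of a product $B_{s_1}\cdots B_{s_n}B_{w_G}$, and put $X=B*a\lambda$. This object is projective by Lemma 11. Index the components of $X_Q$ by $z\in\hat W$, giving the index $z$ to the $za^{-1}$-component of $B$. Then $\operatorname{gr}_yX$ is the sum of the components with $z\lambda=y$.

For $y$ minimal in a closed set $J$, define
$$C_y=X_J/X_{J\setminus\{y\}}\ \subset\ \operatorname{gr}_yX,$$
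$$H_y=\operatorname{Hom}(X,V(y))/\operatorname{Hom}(X,V(y-\delta))\ \subset\ (\operatorname{gr}_yX)^*.$$
The module $C_y$ is free. It is independent of $J$, as (V2) shows at each prime of height one. If $X=\mathbb VP$, then $H_y=\operatorname{Hom}(P,\bar\Delta_R(y))$, which is also free.

We claim that both modules are the direct sums of their $z$-components. By freeness, it suffices to check this at a prime $\mathfrak p$ of height one. Let $\hat W_{\mathfrak p}\subset\hat W$ be generated by the $s_{\alpha+n\delta}$ with $\alpha\in\Phi_\lambda$ and $\alpha^\vee\in\mathfrak p$.

The lattice $X_{\mathfrak p}$ decomposes according to the cosets $\hat W_{\mathfrak p}z$. For Bott–Samelson lattices this follows by induction: either $s\in\hat W_{\mathfrak p}$, or $(\Theta_sX)_{\mathfrak p}=X_{\mathfrak p}\oplus{}^s(X_{s\mathfrak p})$. The decomposition passes to bimodule summands. By regularity, $z\mapsto z\lambda$ is injective on each coset. This proves the claim.

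All these constructions are localizations of graded ones over $S$, with $\deg\mathfrak h=2$. Let $c_z$ and $h_z$ be the graded ranks of the $z$-components of $C_{z\lambda}$ and $H_{z\lambda}$, a generator of degree $j$ counting as $v^j$. Put $e(z)=d(z)-d(a)+l(w_G)$, and define
$$\operatorname{ch}B=\sum_zv^{e(z)}c_z\mathsf A_z,\qquad \operatorname{ch}'B=\sum_zv^{-e(z)}h_z\mathsf A_z .$$

**Lemma 12.** *We have $\operatorname{ch}B_b=\operatorname{ch}'B_b=\underline P_w$.*

*Proof.* For $B=B_{w_G}$, the Schubert basis gives $c_{ga}=v^{2l(g)-l(w_G)}$. The evaluation maps give $h_{ga}=v^{l(w_G)}$. So both characters equal $\mathsf E_\omega$.

Next let $B=B_{s_1}\cdots B_{s_n}B_{w_G}$, and pass to $B_sB$. This replaces $X$ by $\Theta_sX$, graded by $\deg(1\otimes m)=\deg m-1$. Let $z_+=sz_-$ with $d(z_-)=d(z_+)+1$, and put $y_\pm=z_\pm\lambda$. The lattice $\Theta_sV(y_\pm)$ has the subobject $V(y_+)$, generated in degree $1$, with quotient $V(y_-)$, generated in degree $-1$.

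Apply $\Theta_s$ to the subquotient $0\to C_{y_+}\to Y\to C_{y_-}\to0$ from the proof of Lemma 10. The resulting sequence splits by $(*)$, and its maps respect the components. Hence
$$c_{z_\pm}(\Theta_sX)=v^{\pm1}(c_{z_-}+c_{z_+}).$$

The adjunction $\operatorname{Hom}(\Theta_sX,V(y_\pm))\cong\operatorname{Hom}(X,\Theta_sV(y_\pm))$ preserves degrees. Since $X$ is projective, the right side is an extension of $\operatorname{Hom}(X,V(y_-))$ by $\operatorname{Hom}(X,V(y_+))$, with the shifts above. Divide by the corresponding sequence for $y_\pm-\delta$. By (3), the resulting exact sequence respects the components. Comparing Hilbert series gives
$$h_{z_\pm}(\Theta_sX)=v^{-1}h_{z_-}+vh_{z_+}.$$

These formulas say that passing from $B$ to $B_sB$ multiplies both characters by $\underline H_s$. Hence both characters of $B_{s_1}\cdots B_{s_n}B_{w_G}$ equal $\underline H_{s_1}\cdots\underline H_{s_n}\mathsf E_\omega$.

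Both characters are additive. A grading shift multiplies them by mutually inverse powers of $v$. By unitriangularity, $\underline H_b$ is a combination of products $\underline H_{s_1}\cdots\underline H_{s_n}\underline H_{w_G}$ whose coefficients are invariant under $v\mapsto v^{-1}$. The lemma now follows from (K8) and (K7). ∎

### 6.3. Conclusion

Let $X=B_b*a\lambda$, and consider the evaluation pairings $H_y\times C_y\to R$. Components with different indices $z$ are orthogonal.

Let $z\ne w$. By Lemma 12, the generators of the $z$-component of $C_{z\lambda}$ have degree greater than $-e(z)$, and those of $H_{z\lambda}$ have degree greater than $e(z)$. So they pair into $\mathfrak m$. For $z=w$, both components have rank one. Hence, modulo $\mathfrak m$, the pairing vanishes for $y\ne w\lambda$ and has rank at most one for $y=w\lambda$.

On the other hand, $X$ is a non-zero sum of objects $\mathscr B(y)$. Each such summand contributes at least one to the rank at $y$, through its surjection onto $V(y)$. Therefore $X\cong\mathscr B(w\lambda)$.

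Theorem B(2) and Lemma 12 now give
$$[\bar\Delta_{\mathbb C}(y):L(w\lambda)]=\dim_Q\operatorname{gr}_yX=\sum_{z\lambda=y}p_{z,w}(1).\qquad∎$$
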